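# Colorful Carathéodory and Tverberg partitions in strongly polynomial expected time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Las Vegas algorithm for the colorful Carathéodory problem, in its conic and convex forms and with the sharp number of colors, whose expected number of arithmetic operations does not depend on the size of the coordinates. It ends with a simplex-type walk of expected length $O(d^8)$. As a consequence, exact Tverberg partitions and centerpoints can be computed in strongly polynomial expected time in arbitrary dimension. The best previous algorithm is also Las Vegas, but only weakly polynomial.

## 1. Introduction

Bárány's colorful Carathéodory theorem [2] has two forms.

- **Conic form.** If $P_1,\dots,P_d\subset\mathbb R^d$ and $b\in\operatorname{cone}P_i$ for all $i$, then $b\in\operatorname{cone}(v_1,\dots,v_d)$ for some $v_i\in P_i$.
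- **Convex form.** The same holds for $d+1$ sets, convex hulls, and $b=0$.

Bárány and Onn [3] asked how fast such a colorful choice can be found.

### Previous results

Meunier and Sarrabezolles [13, Proposition 3] showed that a simplex algorithm solves the convex form in at most $(d^8+1)\Delta^4$ pivots. Here the input is integral and in general position, and $\Delta$ is its largest absolute $d\times d$ subdeterminant. Meunier, Mulzer, Sarrabezolles and Stein [12] placed the problem in PPAD ∩ PLS. Dutta and Pisula [6] gave a randomized polynomial algorithm when $\Theta(d^2\log d)$ colors are available. Har-Peled and Zhou [9] gave a strongly polynomial approximation algorithm for Tverberg points.

The best known result is due to Hajiaghayi [8] (December 2026). He solves the convex form, and hence Tverberg's problem, by a Las Vegas algorithm whose expected time is polynomial in the bit length $L$ of the input. For Tverberg partitions into $r$ parts, his bound is $\widetilde O(N^{1901}(L+1)^{150})$ bit operations, where $N=\Theta(r^2d)$. His bound on the number of pivots also depends on $L$.

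### New results

An *operation* is an arithmetic operation, a comparison, or a fair coin toss.

**Theorem 1.** Suppose we are given sets $P_1,\dots,P_d\subset\mathbb Q^d$ with $p$ points in total, a vector $b\in\mathbb Q^d$, and, for each $i$, an expression of $b$ as a nonnegative combination of $P_i$. A Las Vegas algorithm finds $v_i\in P_i$ and $\lambda_i\ge0$ with $b=\sum_i\lambda_iv_i$, using an expected number of
$$O(pd^3+d^{45})$$
operations. The expected number of simplex pivots is $O(d^8)$. If the input has length $L$, all computed numbers have $O(d^4L)$ bits. No general position is assumed.

If the expressions of $b$ are not supplied, they are found by solving $d$ linear programs. This task cannot be avoided, since for $P_1=\dots=P_d$ the output is such an expression. With the recently announced strongly polynomial algorithm for linear programming [14], this step is strongly polynomial too. Nothing below relies on [14].

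**Corollary 2.** Theorem 1 also holds in the convex form. Given $t=(r-1)(d+1)+1$ points of $\mathbb Q^d$, with $r\ge2$, a Tverberg partition into $r$ parts and a common point of their convex hulls can be found in $O(t^{45})$ expected operations, on numbers of polynomial length. In particular, an exact centerpoint can be computed in strongly polynomial expected time.

*Proof.* For the convex form, lift $v$ to $(v,1)$ and take $b=(0,1)$.

For Tverberg's problem we use the reduction of Sarkaria and Bárány–Onn [3]. Let $f_1,\dots,f_r$ be the vectors $e_1,\dots,e_{r-1},-\sum_je_j$. The point $x_i$ gives the color $\{(x_i,1)\otimes f_j:j\in[r]\}$. Its average is zero, so no linear program is needed.

A colorful solution assigns to each $i$ a part $j(i)$ and a weight $\lambda_i$, such that the vectors $w_j=\sum_{j(i)=j}\lambda_i(x_i,1)$ satisfy $\sum_jw_j\otimes f_j=0$. Hence all $w_j$ are equal, with last coordinate $1/r$. This gives the partition and the common point. For a centerpoint of $p$ points, take $r=\lceil p/(d+1)\rceil$. ∎

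The algorithm is randomized, and deterministic polynomial time remains open. We have not optimized the exponents.

### Method and credit

From [8] we take the following framework:

- colorful bases are weighted by their determinants, and this weight is routed across facets;
- the total weight is a mixed volume (compare the colorful Gale transform of [1]);
- the Alexandrov–Fenchel inequality is used to compare colors and to obtain a Poincaré inequality.

The last point builds on work of Chen and Liu cited in [8]. We prove the versions we need, and use no counting or sampling algorithm as a black box.

Three ingredients are new.

1. A pivot bound with no dependence on the target or on the bit length (Section 4).
2. A regularized distribution that can be sampled in time depending only on the dimension, however badly the colors are scaled (Sections 5 and 6).
3. A doubling rule, justified by Siu's inequality, that finds a good scaling from these samples (Section 7). It is in the spirit of the hole-weight adjustment of Jerrum, Sinclair and Vigoda for the permanent.

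## 2. Reduction to zero-sum systems

A *system* consists of vectors $s_{ia}\in\mathbb R^n$, for colors $i\in[n]$ and labels $a\in[m]$, such that $\sum_as_{ia}=0$ for every $i$. Lists of different lengths are padded with zeros to a common length $m\ge3$.

For $\sigma\in[m]^n$, let $S_\sigma$ be the matrix with columns $s_{i\sigma_i}$, and let $C_\sigma=S_\sigma\mathbb R_+^n$. We call $\sigma$ a *basis* if $\det S_\sigma\ne0$.

**Core problem.** Given a system with $n\ge2$, $m=n+1$ and at least one basis, and given $b\in\mathbb R^n$, find a basis $\sigma$ with $b\in C_\sigma$.

We reduce Theorem 1 to this problem. We may assume $b\neq0$.

First make the support of each given expression of $b$ linearly independent. Insert its points one at a time into an independent working set, eliminating a point by Carathéodory's argument whenever a dependence appears. This takes $O(pd^3)$ operations. The working coefficients always solve a linear system in the input data, so their lengths do not accumulate. Discard the points outside the supports.

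Next apply Rado's theorem, as in [13]. Maintain a set $I$ of colors whose points span dimension at most $|I|$, starting with $I=[d]$.

- If the dimension is less than $|I|$, discard a color.
- Otherwise, matroid intersection finds either an independent transversal, in which case we stop, or a set $J\subseteq I$ spanning dimension less than $|J|$, in which case we replace $I$ by $J$.

Every color spans $b\ne0$, so $I$ stays nonempty. We end with $n\le d$ colors that span an $n$-dimensional space and have an independent transversal. Identify this space with $\mathbb R^n$ by a coordinate projection. The case $n=1$ is trivial.

Finally, if $b=\sum_vx_vv$ is the expression in color $i$, replace that color by the vectors $x_vv$ together with $-b$. This gives an instance of the core problem. From a solution $b=\sum_i\lambda_is_{i\sigma_i}$, move the terms that use $-b$ to the left side and divide by the resulting positive coefficient of $b$. This solves the original problem.

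## 3. The covering constant

### Mixed volumes

We use the standard properties of the mixed volume $V$ of compact convex sets [15, Chapter 5]. It is symmetric, multilinear, translation invariant, continuous, nonnegative and monotone. We also use two inequalities.

Fix all but $k\ge2$ arguments of $V$, and write $(\cdot)$ for the resulting $k$-linear form. Exponents denote repeated arguments. For $k=2$, the Alexandrov–Fenchel inequality [15, Theorem 7.3.1] states that $(K,M)^2\ge(K,K)(M,M)$.

The second inequality is known as the reverse Khovanskii–Teissier inequality; see [11]. We include its derivation because we need it with fixed arguments.

**Lemma 3.** $\ (H^k)\,(D,K^{k-1})\le k\,(D,H^{k-1})\,(H,K^{k-1})$.

*Proof.* Approximate all bodies by full-dimensional rational polytopes, and add a small rational multiple of their sum to each. By continuity and homogeneity, we may thus assume that they are lattice polytopes with a common normal fan, defining very ample divisors on a complex projective toric variety. Intersection numbers equal mixed volumes up to a common factor [7, §5.4].

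By Bertini's theorem, general divisors representing the fixed arguments cut out an irreducible variety of dimension $k$. On this variety, Siu's criterion [10, Theorem 2.2.15] says that $F-D$ is big whenever $F,D$ are nef $\mathbb Q$-divisors with $F^k>kF^{k-1}D$. Hence $cH-D$ is big for every rational $c>k(D,H^{k-1})/(H^k)$. A multiple of it is then effective, so $(cH-D)K^{k-1}\ge0$. Let $c$ decrease to its bound. ∎

Let $W=W_1\oplus\dots\oplus W_n$ be an orthogonal sum of Euclidean spaces of dimension $m-1$, and put $N=\dim W$. Let $u_{i1},\dots,u_{im}\in W_i$ be unit vectors forming a regular simplex centered at $0$. Put
$$\Delta_i=\{x\in W_i:\langle x,u_{ia}\rangle\le1\text{ for all }a\},$$
and define
$$[K_1,\dots,K_n]=c_0\,V(K_1,\dots,K_n,\Delta_1^{m-2},\dots,\Delta_n^{m-2}).$$
The constant $c_0=c_0(n,m)>0$ is fixed in Lemma 4. Inside brackets, a vector $x$ stands for the segment $[0,x]$.

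We use the following observation twice.

**Face observation.** For $t_i>0$, the polytope $\Pi_t=\sum_it_i\Delta_i$ is a product of simplices. The volume of each of its faces is a constant times a monomial in $t$. The monomial $\prod_it_i^{m-2}$ occurs exactly for the faces $F_\sigma$ with normal cone $\operatorname{cone}(u_{1\sigma_1},\dots,u_{n\sigma_n})$. These faces all have the same volume.

A system is the same thing as a linear map $A:W\to\mathbb R^n$, via $Au_{ia}=s_{ia}$. Let $A_1,\dots,A_n\in W$ be its rows. Call $y\in\mathbb R^n$ *generic* if it lies in no proper subspace spanned by vectors of the system.

**Lemma 4** (compare [8]). For a suitable $c_0$, every system and every generic $y$ satisfy
$$\sum_{\sigma:\ y\in C_\sigma}|\det S_\sigma|=[A_1,\dots,A_n].$$

*Proof.* If $A$ is not surjective, both sides vanish. Otherwise, the projection formula [15, Theorem 5.3.1] shows that $V(A_1,\dots,A_n,\Pi_t^{N-n})$ is a dimensional constant times
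$$\sqrt{\det AA^T}\ \operatorname{vol}(\Pi_t\,|\,\ker A),$$
where the bar denotes orthogonal projection.

On each fiber $\{w:x+A^Tw\in\Pi_t\}$, maximize $\langle y,w\rangle$. The constraint normals are the $s_{ia}$. By duality and genericity, a feasible point is optimal exactly when some $n$ independent active normals have $y$ in the interior of their cone. The optimum is then unique. Hence the projections of the corresponding faces of codimension $n$ tile $\Pi_t\,|\,\ker A$.

The face $F_\sigma$ occurs exactly when $y\in C_\sigma$. Projection multiplies its volume by $|\det S_\sigma|/\sqrt{\det AA^T}$. Now compare coefficients of $\prod_it_i^{m-2}$. ∎

Call this number the *covering constant* $\kappa$. Since generic points are dense, every point $w$ satisfies
$$\sum_{\sigma:\ w\in\operatorname{int}C_\sigma}|\det S_\sigma|\le\kappa. \tag{1}$$
Together with Lemma 4, this gives
$$\max_\sigma|\det S_\sigma|\le\kappa\le m^n\max_\sigma|\det S_\sigma|. \tag{2}$$

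Let $\kappa_i(y)$ be the covering constant after color $i$ is replaced by the list $(y,-y)$. Then $\kappa_i(e_1)$ equals the covering constant $\bar\kappa$ of the system with color $i$ and coordinate $1$ deleted. (In dimension zero this constant is $1$.) For $\chi\in W_i$ we have
$$[\chi,A_2,\dots,A_n]=\tfrac12\sum_a|\langle\chi,u_{ia}\rangle|\cdot\kappa_i(e_1). \tag{3}$$
Indeed, in the system with these rows, only color $i$ has nonzero first coordinates. For almost every target with positive first coordinate, each label $a$ with $\langle\chi,u_{ia}\rangle>0$ therefore contributes $\langle\chi,u_{ia}\rangle\bar\kappa$.

From now on assume $\kappa>0$, and put $\Phi_i(y)=\kappa_i(y)/\kappa$.

**Lemma 5.** Each $\Phi_i$ is a seminorm, and for all $i,j,a,y$,
$$\Phi_j(s_{ia})\,\Phi_i(y)\le4\,\Phi_j(y).$$

*Proof.* Write $s=s_{ia}$. Every system satisfies
$$\kappa_i(s)\le\kappa. \tag{4}$$
To see this, evaluate $\kappa_i(s)$ at a generic point $w$. Each choice $\tau$ from the other colors contributes for at most one sign of $s$. For large $t$, the point $w+ts$ is interior to $\operatorname{cone}(\tau,s)$ for every contributing $\tau$. Now apply (1).

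Homogeneity of $\kappa_i$ is clear. The covering constant is additive under concatenation of zero-sum lists in one color. Group the list $(x+y,-x,-y,-x-y,x,y)$ first into three opposite pairs, and then into two triples. Applying (4) to each triple gives
$$\kappa_i(x+y)+\kappa_i(x)+\kappa_i(y)\ge2\kappa_i(x+y).$$
So $\Phi_i$ is a seminorm.

If $i=j$, or if $s$ and $y$ are dependent, the last claim follows from (4). Otherwise choose coordinates with $s=e_1$ and $y=e_2$, and write $(X,X')=[X,X',A_3,\dots,A_n]$. Let $\chi_i\in W_i$ have inner products $1,-1,0,\dots,0$ with the vectors $u_{i1},\dots,u_{im}$, and define $\chi_j$ likewise. By (3) and (4),
$$(A_1,A_2)=\kappa,\qquad(\chi_j,A_2)=\kappa_j(s),\qquad(\chi_i,A_2)\le\kappa,$$
$$(\chi_i,A_1)=\kappa_i(y),\qquad(\chi_j,A_1)=\kappa_j(y).$$
Applying (3) twice shows that $(\chi_i,\chi_j)$ is the covering constant with color $i$ replaced by $\pm s$ and color $j$ by $\pm y$. By (4), it is at most $\kappa_j(y)$.

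Apply Lemma 3 with $k=2$, $H=[0,\chi_j]+t[0,A_2]$, $D=\chi_i$ and $K=A_1$. It gives
$$2t\,\kappa_j(s)\,\kappa_i(y)\le2\big(\kappa_j(y)+t\kappa\big)^2 .$$
Divide by $2t$ and take the infimum over $t>0$. ∎

## 4. A pivot bound independent of the target

Fix a core instance. Put
$$E=\sum_{i,a}s_{ia}s_{ia}^T,\qquad \|y\|^2=y^TE^{-1}y,\qquad\gamma=\frac{\ln2}{n}.$$
Then $\|s_{ia}\|\le1$. Let $q_i$ be the average of $\Phi_i$ over the unit sphere of this Euclidean norm.

Let $\nu$ be the following law on pairs $(y,\sigma)$. The point $y$ has density proportional to $e^{-\gamma\|y\|}$. Given $y$, each basis with $y\in C_\sigma$ has probability $|\det S_\sigma|/\kappa$.

**Pivot rule.** Start from $(y,\sigma)$ and follow the ray $y+tb$, $t\ge0$, by repeating these steps.

1. Compute $\alpha=S_\sigma^{-1}y$ and $\beta=S_\sigma^{-1}b$. If $\beta\ge0$, output $\sigma$.
2. Among the indices with $\beta_i<0$, choose the first $i$ minimizing $-\alpha_i/\beta_i$.
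3. Replace $\sigma_i$ by a label $a$, chosen with probability proportional to $\max\{0,-(S_\sigma^{-1}s_{ia})_i\}$.

The numbers $(S_\sigma^{-1}s_{ia})_i$ sum to zero and one of them is $1$, so step 3 is well defined.

**Proposition 6.** If the start has law $\nu$, then for every $b$ the expected number of visited bases is at most
$$2+4n^2m\sum_iq_i.$$

*Proof.* Almost surely, $y$ lies in no proper subspace spanned by some of the $s_{ia}$ and $b$. The ray then meets the boundary of a basis cone only by crossing the relative interior of a facet transversally. The walk follows the ray forward and never repeats a basis.

*Visit probabilities.* We claim that, given $y$, every basis whose cone meets the ray is visited with probability $|\det S_\sigma|/\kappa$. We induct on the time at which the ray enters the cone. For time zero, this is the definition of $\nu$.

Otherwise the ray enters through a facet $\operatorname{cone}\tau$, where $\tau$ omits a color $i$. The possible predecessors are the bases $(\tau,a)$ on the other side of this facet, and the ray leaves all of them at this time. Since $\sum_a\det(\tau,s_{ia})=0$, both sides have the same total absolute determinant. Step 3 distributes the incoming probability in proportion to absolute determinants, which proves the claim.

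At a pivot in color $i$ we have $\alpha_i>0$. Put $\theta=1/(2n\gamma)$. Call the pivot *large* if $\alpha_i>\theta$, and *small* otherwise. Let $T$ be the number of visited bases.

*Large pivots.* By Cramer's rule, $\alpha_i=|\det(\tau,y)|/|\det S_\sigma|$. If the ray crosses $\operatorname{cone}\tau$, then $b$ is interior to $\operatorname{cone}(\tau,-y)$. Each $\tau$ has at most $m$ completions. Given $y$, the expected sum of $\alpha_i$ over all pivots in color $i$ is therefore at most
$$\frac m\kappa\sum_{\tau:\ b\in\operatorname{int}\operatorname{cone}(\tau,-y)}|\det(\tau,y)|\le m\,\Phi_i(y),$$
by (1). Since $\mathbb E\|y\|=n/\gamma$, the expected number of large pivots is at most
$$\frac m\theta\cdot\frac n\gamma\sum_iq_i=2n^2m\sum_iq_i.$$

*Small pivots.* Let $U_\sigma=C_\sigma-\mathbb R_+b$ be the set of points $y$ whose ray meets $C_\sigma$. Then
$$\mathbb ET=\sum_\sigma\frac{|\det S_\sigma|}{\kappa}\Pr(y\in U_\sigma).$$
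A small pivot out of $\sigma$ in color $i$ requires $y$ to lie in
$$X=\{y\in U_\sigma:0<(S_\sigma^{-1}y)_i\le\theta\}.$$
The translates $X+k\theta s_{i\sigma_i}$, for $k=0,1,2,\dots$, are disjoint subsets of $U_\sigma$. The $k$-th has probability at least $e^{-\gamma k\theta}\Pr(X)$. Hence
$$\Pr(X)\le\gamma\theta\Pr(U_\sigma)=\Pr(U_\sigma)/(2n).$$
Summing over $i$ and $\sigma$ shows that the expected number of small pivots is at most $\frac12\mathbb ET$.

Thus $\mathbb ET\le1+2n^2m\sum_iq_i+\frac12\mathbb ET$. Since $T\le m^n$ is bounded, the result follows. ∎

It remains to rescale the colors so that the $q_i$ are polynomially bounded, and to produce a start whose law is comparable to $\nu$.

## 5. A regularized distribution

Let $Y_i=\bigcup_a\mathbb R_+u_{ia}$, a star with $m$ legs, and let $Y=\prod_iY_i\subset W$. Write points of $Y$ as $z=(\sigma,\lambda)=\sum_i\lambda_iu_{i\sigma_i}$, so that $Az=S_\sigma\lambda$.

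For $0<\delta\le1$, define a Euclidean norm on $W$ by
$$h(z)^2=\|Az\|^2+\delta^2|z|^2.$$
On the orthant $\sigma$ its Gram matrix is $Q_\sigma=G_\sigma+\delta^2I$, where $G_\sigma=S_\sigma^TE^{-1}S_\sigma$. Since $S_\sigma S_\sigma^T\preceq E$,
$$\delta^2I\preceq Q_\sigma\preceq2I. \tag{5}$$

Let $\mu$ be the probability measure on $Y$ whose density with respect to $d\lambda$ is $\rho/Z_\delta$, where
$$\rho(z)=\det Q_\sigma\;e^{-\gamma h(z)}$$
and $Z_\delta$ is the normalizing constant. For $\delta=0$, the substitution $y=S_\sigma\lambda$ shows that the same formula defines $\nu$. We denote its normalizing constant by $Z_0$.

Let $K$, $H$ and $B_i$ be the convex sets in $W$ with support functions $h(z)$, $\|Az\|$ and $|z_i|$. Then $H\subseteq K$ and $\delta B_i\subseteq K$.

In the metric $h$, the set $\Sigma=Y\cap\{h=1\}$ is a union of spherical simplices, one for each $\sigma$. Let $\omega$ be spherical area, multiplied by $\sqrt{\det Q_\sigma}$ on the simplex $\sigma$. In polar coordinates, $\det Q_\sigma\,d\lambda=r^{n-1}dr\,d\omega$. So under $\mu$, the direction $z/h(z)$ has law proportional to $\omega$, and $\gamma h(z)$ is an independent sum of $n$ standard exponential variables.

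The next lemma uses Hilbert's spectral reading of the Alexandrov–Fenchel inequality.

**Lemma 7.** There is a constant $c=c(n,m)>0$ such that the following hold.

(a) $[D,K^{n-1}]=c\int_\Sigma h_D\,d\omega$ for every compact convex $D$, where $h_D$ is its support function.

(b) $\int_\Sigma(Q_\sigma^{-1})_{ii}\,d\omega=n\int_\Sigma\lambda_i^2\,d\omega$.

(c) Every smooth compactly supported function $f$ on $W$ satisfies
$$\operatorname{Var}_\mu f\le7n\gamma^{-2}\delta^{-2}\;\mathbb E_\mu\sum_i\Big(\frac{\partial f}{\partial\lambda_i}\Big)^2 .$$

*Proof.* Let $M$ be a smooth convex body of positive curvature, with support function $g$. Let $F$ be a proper face of $\Pi_t$. Consider the part of $\partial(M+\Pi_t)$ whose normals lie in the relative interior of the normal cone of $F$. It projects onto the corresponding part of $\partial(M|F^\perp)$, and its fibers are translates of $F$. On these normals, the surface area measure of $M+\Pi_t$ is therefore $\operatorname{vol}F$ times that of $M|F^\perp$.

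Integrating $h_D$ against the surface area measure of $M+\Pi_t$ gives $N\,V(D,(M+\Pi_t)^{N-1})$. Comparing coefficients of $\prod_it_i^{m-2}$ by the face observation, we obtain
$$[D,M^{n-1}]=c\int_\Sigma h_D\,\det(\nabla_\Sigma^2g+gI)\,d\omega. \tag{6}$$
Here we have passed to $h$-orthonormal coordinates in each orthant. This change of coordinates contributes the factor $\sqrt{\det Q_\sigma}$ in $\omega$, and the determinant in (6) is the usual density of the surface area measure. Taking $M=K$ gives (a).

Next, smooth functions $f,g$ on the sphere $\{h=1\}$ satisfy Green's formula
$$\int_\Sigma g\,\Delta_\Sigma f\,d\omega=-\int_\Sigma\langle\nabla_\Sigma g,\nabla_\Sigma f\rangle\,d\omega. \tag{7}$$
To check that the boundary terms cancel, consider a facet $\tau$ omitting color $i$, with Gram matrix $Q_\tau$. Let $u_{ia}^\perp$ be the component of $u_{ia}$ that is $h$-orthogonal to the span of this facet. The simplex $(\tau,a)$ has inward unit normal $u_{ia}^\perp/h(u_{ia}^\perp)$ and weight $\sqrt{\det Q_\tau}\,h(u_{ia}^\perp)$. The weighted normals sum to zero, because $\sum_au_{ia}=0$.

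For $f=|z_i|^2$ we have $\Delta_\Sigma f=2(Q_\sigma^{-1})_{ii}-2n\lambda_i^2$. Formula (7) with $g=1$ gives (b).

For (c), first let $f$ be smooth on $\{h=1\}$, and extend it homogeneously with degree one. For small $\varepsilon$, the function $h+\varepsilon f$ is the support function of an admissible body $M$. Extend the bracket linearly to differences of support functions. Differentiating (6) in $\varepsilon$ and using (7) gives
$$[f,f,K^{n-2}]=c\int_\Sigma\Big(f^2-\frac{|\nabla_\Sigma f|^2}{n-1}\Big)d\omega.$$
The Alexandrov–Fenchel inequality for $K$ and $M$ reduces to $[f,K^{n-1}]^2\ge[K^n][f,f,K^{n-2}]$. With $\omega$ normalized, this says
$$\operatorname{Var}_\omega f\le\frac1{n-1}\mathbb E_\omega|\nabla_\Sigma f|^2. \tag{8}$$

Now let $f$ be as in (c). Following Bobkov [4], write $z=r\xi$ with $r=h(z)$, and split
$$\operatorname{Var}_\mu f=\mathbb E_\xi\operatorname{Var}_rf+\operatorname{Var}_\xi\mathbb E_rf .$$
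The standard exponential law has Poincaré constant $4$ [5]. By tensorization, the law of $r$ has Poincaré constant at most $4n\gamma^{-2}$, and this bounds the first term. By (8) and Cauchy–Schwarz, the second term is at most $\frac{\mathbb Er^2}{n-1}\mathbb E_\mu|\nabla f|_h^2$, and
$$\frac{\mathbb Er^2}{n-1}=\frac{n(n+1)}{(n-1)\gamma^2}\le3n\gamma^{-2}.$$
Finally, by (5), $|\nabla f|_h^2=(\nabla_\lambda f)^TQ_\sigma^{-1}\nabla_\lambda f\le\delta^{-2}|\nabla_\lambda f|^2$. ∎

Define the *defects* and the *good set* by
$$\eta_i(\sigma)=\delta^2(Q_\sigma^{-1})_{ii}\in[0,1],\qquad\mathcal G=\Big\{(\sigma,\lambda):\sum_i\eta_i(\sigma)\le\tfrac12\Big\}.$$

**Lemma 8.**

(a) $\mathbb E_\mu\eta_i\le\frac12n^2m\,\delta\,q_i$.

(b) On $\mathcal G$, the choice $\sigma$ is a basis and $\mu\le2\nu$.

(c) $q_i\,\mu(\mathcal G)\le4/(m\delta)$.

Note that (a) involves $q_i$ alone, so it holds however large the other $q_j$ are.

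*Proof.* We first show that
$$\frac{[B_i,H^{n-1}]}{[H^n]}=\frac m2\,q_i. \tag{9}$$
Choose coordinates with $E=I$. A Euclidean unit ball is a Minkowski integral of segments $[-w/2,w/2]$, with respect to a rotation-invariant measure satisfying $\int\frac12|\langle w,x\rangle|\,dw=|x|$. Represent $B_i$ and the unit ball of $\mathbb R^n$ in this way. The image of the latter under $A^T$ is $H$.

Let $w^*=w_2\times\dots\times w_n$ be the generalized cross product. After a change of coordinates, (3) reads
$$[\chi,A^Tw_2,\dots,A^Tw_n]=\tfrac12\sum_a|\langle\chi,u_{ia}\rangle|\,\kappa_i(w^*).$$
Integrating gives
$$[B_i,H^{n-1}]=m\int\kappa_i(w^*),\qquad[H^n]=\kappa\int|\det(w_1,\dots,w_n)|=2\kappa\int|w^*|.$$
Rotation invariance now gives (9).

(a) On $\Sigma$ we have $\delta\lambda_i\le1$. By Lemma 7(b) and 7(a), with $\omega$ normalized,
$$\mathbb E_\mu\eta_i=n\delta^2\,\mathbb E_\omega\lambda_i^2\le n\delta\,\mathbb E_\omega\lambda_i=n\delta\,\frac{[B_i,K^{n-1}]}{[K^n]}.$$
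By $H\subseteq K$, Lemma 3 and (9),
$$\frac{[B_i,K^{n-1}]}{[K^n]}\le\frac{[B_i,K^{n-1}]}{[H,K^{n-1}]}\le n\,\frac{[B_i,H^{n-1}]}{[H^n]}=\frac{nm}2\,q_i.$$

(b) and (c). By Lemma 7(a), $Z_\delta=c'[K^n]$ for all $\delta>0$, with $c'$ independent of $\delta$. Letting $\delta\to0$, Fatou's lemma gives $Z_0\le c'[H^n]$. Hence, by monotonicity and (9),
$$\frac{Z_\delta}{Z_0}\ge\frac{[K^n]}{[H^n]}\ge\max\Big\{1,\frac{m\delta q_i}2\Big\}.$$
On $\mathcal G$,
$$\frac{\det G_\sigma}{\det Q_\sigma}=\det(I-\delta^2Q_\sigma^{-1})\ge1-\sum_i\eta_i\ge\frac12.$$
Also $h(z)\ge\|Az\|$. So $\mu\le2(Z_0/Z_\delta)\,\nu$ on $\mathcal G$, which proves both claims. ∎

## 6. Sampling

From now on,
$$m=n+1,\qquad\delta=\frac1{512\,m^5},\qquad\Lambda=2\delta^{-2}=O(n^{10}).$$

Cut each star $Y_i$ into unit intervals, called *cells*. Two distinct cells are *neighbors* if they share an endpoint, so each cell has at most $m$ neighbors. Products of cells are cubes $x=(\sigma,k)$, with $k\in\mathbb Z_{\ge0}^n$ and $\lambda\in k+[0,1]^n$. Write $x\sim x'$ if $x'$ is obtained from $x$ by replacing one cell by a neighbor. Put
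$$w(x)=\det Q_\sigma\cdot2^{-\lceil h(\sigma,k)/n\rceil},\qquad\pi(x)=\frac{w(x)}{\sum_{x'}w(x')}.$$
Let $\hat\mu$ be the law of a uniform point in a cube drawn from $\pi$.

By (5), $h$ varies by at most $\sqrt{2n}\le n$ on a cube. So $\frac12\le\rho(z)/w(x)\le4$ for $z\in x$, and therefore
$$\tfrac18\mu\le\hat\mu\le8\mu. \tag{10}$$

Changing one label changes $\det Q_\sigma$ by a factor of at most $\Lambda$, because the relevant Schur complements lie in $[\delta^2,2]$. Suppose $z$ is interior to a cube that touches $x$ and differs from $x$ in $r$ cells. Then
$$\rho(z)\le8\Lambda^rw(x). \tag{11}$$
In particular, $w(x')\le16\Lambda\,w(x)$ whenever $x\sim x'$.

**Lemma 9.** One can sample from $\pi$, to within any fixed inverse-polynomial total variation error, in $O(n^{41}\log n)$ operations.

*Proof.* Use the lazy Metropolis chain with transition probabilities
$$P(x,x')=\frac1{2nm}\min\Big\{1,\frac{w(x')}{w(x)}\Big\}\ge\frac1{32nm\Lambda}\qquad(x\sim x').$$
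To bound its spectral gap, it suffices to consider finitely supported functions $f$ on the cubes. We interpolate $f$ and apply Lemma 7(c).

Let $\varepsilon=1/(nm\Lambda)$. On each star choose a partition of unity $(\varphi_c)$, indexed by the cells and smooth on each leg, with these properties:

- $\varphi_c$ is supported within distance $\varepsilon$ of $c$, measured along the star;
- near the center, the functions of the $m$ central cells are all equal to $1/m$;
- on the cell $c$ we have $\sum_{c'\ne c}|\varphi_{c'}'|\le2/\varepsilon$.

These functions extend smoothly to $W_i$ with compact support. So Lemma 7(c) applies to
$$\tilde f(z)=\sum_xf(x)\prod_j\varphi_{x_j}(z_j).$$
We have $\tilde f=f(x)$ on a fraction at least $(1-2\varepsilon)^n\ge\frac12$ of each cube $x$. By (10),
$$\operatorname{Var}_\pi f\le16\operatorname{Var}_\mu\tilde f.$$

Let $z_i$ lie in the cell $c$. Using $\sum_{c'}\varphi'_{c'}=0$, Jensen's inequality and Cauchy–Schwarz, we get
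$$\Big(\frac{\partial\tilde f}{\partial\lambda_i}\Big)^2\le\frac4{\varepsilon^2}\sum_{x:\,x_i=c}\ \prod_{j\ne i}\varphi_{x_j}(z_j)\sum_{x'\sim x,\ x_i'\ne c}\big(f(x')-f(x)\big)^2 .$$
The left side vanishes unless $z_i$ lies in a part of $c$ of length $2\varepsilon$. Multiply by $\rho$, use (11), and integrate. Each coordinate $j\ne i$ contributes a factor of at most $1+m\varepsilon\Lambda=1+1/n$. Hence
$$\mathbb E_\mu|\nabla_\lambda\tilde f|^2\le O(\varepsilon^{-1})\sum_{x\sim x'}\pi(x)\big(f(x')-f(x)\big)^2 .$$
Combining these bounds, the inverse spectral gap is
$$O(n^3\Lambda)\cdot O(nm\Lambda)\cdot O(nm\Lambda)=O(n^{37}).$$

Start at any cube $x_0$ with $k=0$. Then $w(x_0)\ge\delta^{2n}$, while
$$\sum_xw(x)\le(2m)^n\sum_k2^{-\delta|k|_1/n^{3/2}}=n^{O(n)}.$$
So $\log(1/\pi(x_0))=O(n\log n)$, and $O(n^{38}\log n)$ steps suffice.

A step costs $O(n^3)$ operations. The ceiling in $w$ is a polynomially bounded integer, found by binary search using the rational number $k^TQ_\sigma k$. Each random choice can be simulated with $O(\log n)$ coin tosses, with any desired inverse-polynomial error. ∎

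## 7. Scaling the colors, and proof of Theorem 1

In this section $\kappa$, $\kappa_i$ and $\Phi_i$ refer to the input core instance. For positive $R_1,\dots,R_n$, the scaled system $(R_is_{ia})$ has the same solutions, and its seminorms are $\Phi_i/R_i$. We write $q_i(R)$, $\mu_R$ and $\hat\mu_R$ for the corresponding objects of the scaled system.

For the analysis only, define
$$R_i^*=\sum_{k=1}^n\Phi_i(e_k).$$
This is positive because a basis exists. Lemma 5 gives $R_j^*\,\Phi_i(s_{ja})\le4R_i^*$ for all $i,j,a$.

**Lemma 10.** If $R_j\le\Gamma R_j^*$ for all $j$, then $q_i(R)\le4m\,\Gamma R_i^*/R_i$.

*Proof.* A unit vector for the norm of the scaled system can be written as $y=\sum_{j,a}g_{ja}R_js_{ja}$ with $\sum g_{ja}^2=1$. Then $\sum|g_{ja}|\le\sqrt{nm}\le m$. Since $\Phi_i$ is a seminorm, $\Phi_i(y)\le4m\Gamma R_i^*$. ∎

One attempt of the algorithm consists of three steps. We first analyze them assuming exact samples from $\hat\mu_R$.

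### Step 1: rough scaling

Let $J$ be the least power of two with $J\ge100n^3$. Put $v_j=\sum_at_{ja}s_{ja}$, where the $t_{ja}$ are independent and uniform in $\{1,\dots,J\}$. Set
$$R_i=\sum_k|\det(v_1,\dots,v_{i-1},e_k,v_{i+1},\dots,v_n)|.$$
Abort if some $R_i$ is zero. We claim that, with probability at least $0.99$,
$$n^{-O(n)}\le\frac{R_i}{\kappa R_i^*}\le n^{O(n)}\qquad\text{for all }i. \tag{12}$$

Let $D_{ik}=\max_\tau|\det(\tau,e_k)|$, where $\tau$ ranges over the choices omitting color $i$. The $(i,k)$ determinant above has absolute value at most $(mJ)^nD_{ik}$.

For a lower bound, start from a maximizing $\tau$ and replace its vectors by the $v_j$, one at a time. The new determinant is affine in $t_{j\tau_j}$, with slope equal to the previous determinant. So at most one value of $t_{j\tau_j}$ loses more than a factor of $2$ in absolute value. With probability at least $1-n^3/J$, each $(i,k)$ determinant therefore has absolute value at least $2^{-n}D_{ik}$.

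By (2), $D_{ik}\le\kappa_i(e_k)\le m^nD_{ik}$. This proves (12).

### Step 2: doubling

Repeat the following round. Estimate each mean $\mathbb E_{\hat\mu_R}\eta_i$ from $O(n\log n)$ independent samples. Double every $R_i$ whose estimate exceeds $1/(8n)$. If there is no such $i$, go to Step 3.

We allow $O(n^2\log n)$ rounds, and abort if more are needed. By Chernoff's bound, with probability at least $0.99$ the following hold in every round:

- a color with mean at most $1/(16n)$ is not doubled;
- a color with mean at least $1/(4n)$ is doubled.

Assume this and (12). Let $\Gamma$ be the initial value of $\max_iR_i/R_i^*$. We claim that $R_j\le\Gamma R_j^*$ holds for all $j$ throughout.

Suppose it holds at the start of a round, and that $R_i>\Gamma R_i^*/2$. Then $q_i(R)\le8m$ by Lemma 10. By (10) and Lemma 8(a),
$$\mathbb E_{\hat\mu_R}\eta_i\le32\,n^2m^2\delta\le\frac1{16n}.$$
So $R_i$ is not doubled, which proves the claim.

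By (12), each $R_i$ is therefore doubled only $O(n\log n)$ times, and the allowed number of rounds suffices.

At termination, all means are below $1/(4n)$. Markov's inequality gives $\hat\mu_R(\mathcal G)\ge\frac12$, and so $\mu_R(\mathcal G)\ge\frac1{16}$ by (10). By Lemma 8(c),
$$q_i(R)\le\frac{64}{m\delta}\qquad\text{for all }i.$$
By Proposition 6, a walk started from the law $\nu$ of the scaled system visits on average at most
$$T_0=2+256\,n^3/\delta=O(n^8)$$
bases.

### Step 3: pivoting

Draw a fresh sample $(\sigma,\lambda)$ from $\hat\mu_R$, and abort if it is not in $\mathcal G$. Otherwise run the pivot rule in the scaled system from $(S_\sigma\lambda,\sigma)$, for at most $64T_0$ pivots.

On $\mathcal G$ we have $\hat\mu_R\le16\nu$, by (10) and Lemma 8(b). By Markov's inequality, this step succeeds with probability at least $\frac12-\frac{16}{64}=\frac14$.

### Finite randomness

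We replace exact samples from $\pi$ by those of Lemma 9, and simulate each random label in the pivot rule with $O(\log n)$ coin tosses. The total error can be made less than $0.01$.

The only remaining continuous choice is the uniform point $\lambda$ of a cube in Step 3. The pivot rule depends on $\lambda$ only through comparisons between ratios $-\alpha_i/\beta_i$. Over all bases, these comparisons are the signs of at most $n^2m^n$ linear forms in $\lambda$.

Subdivide the cube into subcubes of side $2^{-\ell}$. A hyperplane meets at most a fraction $(n+1)2^{-\ell}$ of them. Indeed, it meets at most $n+1$ subcubes in each column parallel to the axis of its largest coefficient. On the subcubes met by none of our hyperplanes, the behavior of the rule is constant. We may therefore use a random grid point with $\ell=O(n\log n)$, at an additional error below $0.01$. This precision does not depend on the input numbers.

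### Conclusion

An attempt succeeds with probability at least $0.98/4-0.02>1/5$, and we repeat attempts until one succeeds. Every output is correct, because the rule stops only after checking $S_\sigma^{-1}b\ge0$ exactly.

An attempt uses $O(n^3\log^2n)$ samples and $O(n^8)$ pivots. By Lemma 9 it costs $O(n^{44}\log^3n)=O(n^{45})$ operations. Together with Section 2, this gives the operation and pivot counts of Theorem 1.

It remains to bound the lengths of the numbers.

- After clearing denominators in each color, the core instance has entries of $O(dL)$ bits, by Cramer's rule.
- Each $R_i$ is a sum of determinants times $2^{O(n^2\log n)}$. So the entries of the scaled system and of $E$ have $O(d^2L)$ bits.
- The matrices $Q_\sigma$, written over a common denominator, have entries of $O(d^3L)$ bits. Their minors have $O(d^4L)$ bits.
- A state of the Markov chain consists of polynomially bounded integers, and neighboring states have exponents $\lceil h/n\rceil$ differing by at most one. We compute only ratios of weights.

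Every weight ratio and every pivot is computed afresh from these data by Gaussian elimination, so lengths do not accumulate. This proves Theorem 1. ∎

## References

1. K. Adiprasito, P. Brinkmann, A. Padrol, P. Paták, Z. Patáková, R. Sanyal, *Colorful simplicial depth, Minkowski sums, and generalized Gale transforms*, Int. Math. Res. Not. (2019).
2. I. Bárány, *A generalization of Carathéodory's theorem*, Discrete Math. 40 (1982), 141–152.
3. I. Bárány, S. Onn, *Colourful linear programming and its relatives*, Math. Oper. Res. 22 (1997), 550–567.
4. S. Bobkov, *Spectral gap and concentration for some spherically symmetric probability measures*, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 1807 (2003).
5. S. Bobkov, M. Ledoux, *Poincaré's inequalities and Talagrand's concentration phenomenon for the exponential distribution*, Probab. Theory Related Fields 107 (1997).
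6. K. Dutta, K. Pisula, *Near-optimal centerpoints in polynomial time in the ambient dimension*, arXiv:2611.24780.
7. W. Fulton, *Introduction to Toric Varieties*, Princeton University Press, 1993.
8. M. Hajiaghayi, *Exact Tverberg partitions and colorful Carathéodory in polynomial time*, arXiv:2612.17339.
9. S. Har-Peled, T. Zhou, *Improved approximation algorithms for Tverberg partitions*, arXiv:2007.08717.
10. R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.
11. B. Lehmann, J. Xiao, *Correspondences between convex geometry and complex geometry*, Épijournal Géom. Algébrique 1 (2017).
12. F. Meunier, W. Mulzer, P. Sarrabezolles, Y. Stein, *The rainbow at the end of the line: a PPAD formulation of the colorful Carathéodory theorem with applications*, SODA 2017; arXiv:1608.01921.
13. F. Meunier, P. Sarrabezolles, *Colorful linear programming, Nash equilibrium, and pivots*, arXiv:1409.3436.
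14. OpenAI, *Strongly polynomial linear programming*, preprint, November 2026. See also *Strongly polynomial linear programming in $O(nm^2+m^{50})$ operations*, arXiv:2612.15390.
15. R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge University Press, 2014.
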